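# Recursive Projected Subspace Clustering, or Learning a Union of Subspaces in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider subspace clustering in the semi-random model. There are $J$ unknown $r$-dimensional subspaces of $\mathbb R^n$ in arbitrary position, and each data vector is drawn isotropically from one of them. For any one subspace, this is a robust PCA problem in which almost all of the data are outliers. Known efficient methods need the subspaces to have small affinity or to be generic. Without such assumptions, the known running times are superpolynomial in $J$, even for hyperplanes. We give an algorithm that, with high probability, recovers all the subspaces exactly. Its running time and sample size are polynomial in $n$, in the inverse of the smallest mixing weight, and in the logarithm of the inverse separation. This holds for every $r$ and $J$. The algorithm follows the loop of Recursive Projected CS (ReProCS): it projects fresh data perpendicular to a subspace estimate and uses the residuals to compute a better estimate. Unlike ReProCS, it needs no initial estimate.

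## I. Introduction

Many data sets lie on a union of several subspaces. Examples are feature tracks of rigidly moving objects, images of faces under varying light, and input-output records of switched linear systems. Finding the subspaces from unlabeled data is called subspace clustering [1], [2].

A standard setting for its analysis is the semi-random model [3], in which the subspaces are deterministic and the points are uniformly distributed on them. In this model a few points per subspace determine the answer, so the difficulty is computational. We ask whether the subspaces can be found in time polynomial in both their number and the dimension, however they are arranged.

### A. Related Work

Let $p$ be the smallest fraction of the data that lies on one subspace. Random sampling [4] needs on the order of $p^{-r}$ trials. Generalized PCA [1] fits polynomials of degree $J$ in $n$ variables. The algorithm of Hardt and Moitra [5] is efficient when one subspace holds more than a fraction $r/n$ of the data.

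Sparse subspace clustering [2], [3], [6] and correlation thresholding [7] run in polynomial time. Their guarantees need the affinity $\|P_i'P_j\|_F/\sqrt r$ between orthonormal bases to be small. This fails for nearby subspaces, and it always fails when the codimension is small. The algebraic method of [8] needs non-degeneracy conditions instead.

Chen, Li and Song [9] singled out hyperplanes, $r=n-1$, as a hard case. For uniform weights they obtained a running time that grows as $\exp(\tilde O(J^{0.6}))$. Diakonikolas and Kane [10] improved this to quasi-polynomial. For general dimensions, Anderson et al. [11] obtained time $n^{O(1)}f(1/p)$ for a rapidly growing $f$. Their result also allows non-isotropic components and outliers.

Liu and Li [12], and then Diakonikolas and Kane [13], showed how to estimate high-order tensors $\sum_jp_jv_j^{\otimes t}$ without writing them down. Polynomial-time algorithms are now known for several models in which each component is described by one vector $v_j$ [14]–[17]. A subspace of large dimension and codimension has no such description, and its moment tensors do not have low rank.

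### B. Our Contributions

We prove that semi-random subspace clustering with subspaces of equal dimension is solvable in polynomial time, with no affinity or genericity condition. As far as we know, no such result was available even for hyperplanes.

The organizing idea comes from ReProCS, due to Qiu, Vaswani, Lois and Hogben [18]. After data are projected perpendicular to a subspace estimate, what remains of that subspace is only as large as the estimation error. An update computed from a fresh batch therefore has an error tied to the current error, and repeating the update makes the error decay. We use the projected residual to suppress the distant subspaces. We then show that the moments of the remaining data have an effective rank governed by the current error, and not by $r$ or $n$.

Several tools are borrowed.

- Compressing tensor powers by nested PCA is from [12], [13]. Our moment estimator is essentially the Hermite estimator of [13], with a weight attached.
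- Probing a moment tensor with a data point appears in [12]. Probing it with a lucky Gaussian vector appears in [19].
- Descending on the smallest residual variance is from [20]. Measuring that variance by a Fourier transform is from [9].

The new steps are a positive dual measure whose size is controlled by the projection error, and an update whose polynomial degree is matched to that error.

### C. Paper Organization

Section II collects notation and tools, and Section III states the model. Section IV gives the theorem and the algorithm. Section V defines the quantities used in the proof, which is in Section VI. Section VII concludes. Auxiliary proofs are in the appendices.

## II. Notation and Background

### A. Notation

A prime denotes transpose, without conjugation, and $\mathrm i=\sqrt{-1}$. A *basis matrix* has orthonormal columns. The spectral, Frobenius and nuclear norms are $\|\cdot\|_2$, $\|\cdot\|_F$ and $\|\cdot\|_*$. The entrywise bilinear pairing of matrices or tensors is $\langle\cdot,\cdot\rangle$. The coefficient of $s^k$ in $f$ is $[s^k]f$. The letter $\xi$ always denotes a standard Gaussian vector independent of everything else.

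Let $\mathcal F$ be the set of symmetric $n\times n$ matrices with $0\preceq X\preceq I$. The map $\operatorname{clip}$ truncates eigenvalues to $[0,1]$. It is the Frobenius projection onto $\mathcal F$.

We use a size parameter $N$ and put $L=\log N$. The letters $C,c$ denote positive absolute constants that may change from line to line. A quantity is *polynomial* if it is at most $N^C$. A probability is *noticeable* if it is at least $N^{-C}$.

### B. Results on Gaussian vectors

**Theorem 2.1 (Hanson–Wright [21]).** Let $g$ be a centered Gaussian vector with covariance at most $2I$. Let $A$ be a real square matrix and $m\ge1$. Then the $L^m$ norm of $g'Ag-\mathbf E[g'Ag]$ is at most $C(\sqrt m\|A\|_F+m\|A\|_2)$. Its absolute value obeys the same bound with probability at least $1-e^{-m}$.

**Theorem 2.2 (Hypercontractivity [22]).** A real polynomial $f$ of degree at most $t$ satisfies $(\mathbf Ef(\xi)^4)^{1/2}\le3^t\,\mathbf Ef(\xi)^2$.

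**Lemma 2.3.** Let $w$ be a random vector independent of $\xi$. If $\mathbf P(\xi+w\in E)\ge1/2$, then $\mathbf P(\xi\in E)\ge\frac14\exp(-\mathbf E\|w\|^2)$.

**Lemma 2.4.** Let $g\sim\mathcal N(m,I+S)$ with $\|S\|_2\le1$. Let $Q$ be a real tensor of order $t$, and let $0<s\le1/2$. Then
$$\mathbf E|\langle Q,(g+\mathrm i\xi)^{\otimes t}\rangle|^2\le t!\,\|Q\|_F^2\,(6/s)^t\exp\big(s\|m\|^2+s^2\|S\|_F^2\big).$$
If $g$ is standard, the left side is at most $2^t\,t!\,\|Q\|_F^2$.

### C. Results from complex analysis

**Lemma 2.5.** There is an absolute $\delta_0>0$ with the following property. Let $\tau\ge1$ be an integer. Let $\phi$ be analytic on $|\sigma|\le3$, real on the real axis, and bounded by $\delta_0\tau$ on that disc. Put $F(\sigma)=\exp(\tau\sigma+\phi(\sigma))$. Then $[\sigma^\tau]F\ge c$. Also, for some $\varrho\in[1/2,2]$,
$$\frac1{2\pi}\int_{-\pi}^{\pi}|F(\varrho e^{\mathrm i\theta})|\,\varrho^{-\tau}\,d\theta\le C\,[\sigma^\tau]F .$$

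**Lemma 2.6.** Let $f$ be analytic and bounded by $A$ on $\{|\alpha_1|,|\alpha_2|\le60\}$. Suppose that its values on the equispaced $(d+1)\times(d+1)$ grid in $[-1,1]^2$ are known to within $\epsilon$. Then polynomial interpolation gives each Taylor coefficient of $f$ of degree at most $d$ in each variable to within $30^d\epsilon+2^{-d}A$.

Lemmas 2.3–2.6 are proved in Appendix A.

## III. Problem Definition and Model Assumptions

**Signal Model 3.1.** Let $1\le r<n$. Let $P_1,\dots,P_J$ be unknown $n\times r$ basis matrices, and put $\Pi_j=P_jP_j'$. A sample is $x=P_j\zeta$, where the hidden label $j$ has probability $p_j$ and $\zeta\sim\mathcal N(0,I_r)$. Samples are independent. We know $r$ and an integer $N$ such that $n\le N$ and every $p_j\ge1/N$.

In particular $J\le N$. The goal is to output $\Pi_1,\dots,\Pi_J$. If the subspaces are distinct, then almost surely a sample lies in only one of them, so this also clusters the data without error.

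The model of [3] places the points uniformly on the unit sphere of each subspace. Multiplying each point by an independent $\chi_r$ variable converts that model to ours.

We count operations on exact real numbers. Sampling a Gaussian, evaluating an elementary function and diagonalizing a symmetric matrix are treated as polynomial-time primitives.

## IV. The Algorithm and its Performance Guarantee

### A. Performance guarantee

**Theorem 4.1.** There are absolute constants $C$ and $N_0$ such that the following holds. Assume Signal Model 3.1 with $N\ge N_0$. Let $\Delta\in(0,1]$ be a known number with $\|\Pi_i-\Pi_j\|_2\ge\Delta$ for all $i\ne j$. Then

1. Algorithm 3 uses at most $N^C\log^2(2/\Delta)$ samples and operations;
2. with probability at least $1-1/N$, its output is exactly $\{\Pi_1,\dots,\Pi_J\}$.

For equal weights the cost is $(nJ)^{O(1)}\log^2(2/\Delta)$. The subspaces may intersect in any pattern and may be exponentially close to each other.

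### B. The algorithm

There are three parts. The first two use updates $B(g)$ and $\beta_a(g)$, which are defined in Section V and computed from fresh samples. Let $R_0$ be a large absolute constant, and put
$$K_*=2R_0L,\qquad \omega=1000\sqrt{K_*}.$$

The coarse stage keeps a short list of matrices. For each $j$, some member of the list is within squared Frobenius distance $K$ of $\Pi_j$. The stage reduces $K$ from $r$ to $O(L)$.

**Algorithm 1 (coarse stage).** Set $\mathcal L=\{0\}$ and $K=r$. While $K>R_0L$, put $R=K/L$ and do the following.

1. *Update.* For each $X\in\mathcal L$, draw $N^2$ samples $x_0$. For each of them, form $g=x_0/\sqrt2+(I-X/2)^{1/2}\xi$ and compute an estimate $\hat B$ of $B(g)$. The candidates are $X$ and the matrices $\operatorname{clip}(X+2^i\hat B)$ for integers $|i|\le CL$.
2. *Prune.* Draw $N^2$ samples $x$. For each one, keep a candidate $X$ that minimizes $2x'(I-X)x+\|X\|_F^2-r$. These form the new $\mathcal L$.
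3. Replace $K$ by $K(1-R^{-1/4}/2)$.

For each $X\in\mathcal L$, return the basis matrix $\hat P$ of its top $r$ eigenvectors.

The fine stage finds a vector that is almost normal to one of the subspaces. Each round halves the bound on its error.

**Algorithm 2 (fine stage).** For rounds $i=0,1,\dots,k$, put $\rho=2^{-i}/5$ and do the following.

1. *Propose.* Generate $N^Ck$ independent candidates. For each, pick $\hat P$ at random from the output of Algorithm 1, put $\Phi=I-\hat P\hat P'$, and draw $g\sim\mathcal N(0,I_r)$.
   - In round 0, take a unit vector $e\perp\hat P$ and $\vartheta$ uniform in $[-1,1]$. Put $a=\omega\vartheta e$. The candidate is $(a-\hat P\beta_a(g))/\omega$.
   - In later rounds, let $v$ be the current vector and draw a sample $x_0$. Put $a=\omega v/\rho-\Phi x_0$. The candidate is $\rho(a-\hat P\beta_a(g))/\omega$.
2. *Test.* Discard a candidate $v^+$ if $\|v^+\|<0.9$ in round 0, or if $\|v^+-v\|>2\rho$ in a later round. For each remaining one, average $\cos(\sqrt{24L}\,x'v^+/\rho)$ over $N^Ck$ fresh samples. Take as the new $v$ any candidate whose average is at least $N^{-2}$.

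Return $v/\|v\|$.

The last part collects $n-r$ such normals, filtering the data after each one.

**Algorithm 3 (exact recovery).** Put $\delta=\Delta N^{-C_1}$ for a large constant $C_1$, and $k=\lceil(2N^5+1)\log_2(1/\delta)\rceil$. Discard every sample that lies in a subspace already found. Repeat the following until a test batch of $N^2$ samples is discarded entirely.

1. For $h=1,\dots,n-r$:
   - Call a sample *accepted* if $|v_l'x|\le\theta_l$ for all $l<h$.
   - Project accepted samples onto $\{v_1,\dots,v_{h-1}\}^\perp$. Run Algorithms 1 and 2 in that space to get $v_h$.
   - Put $\theta_h=\delta^{2m}$, with $m$ uniform in $\{1,\dots,N^5\}$.
2. Output the projector onto the span of $r$ fresh samples that pass all $n-r$ tests.

The algorithm gives up if a step cannot be carried out or if it exceeds the budget in Theorem 4.1.

### C. Discussion

Suppose that the current squared error is $K=RL$. We weight each sample by $\exp(-\|\Phi x\|^2/2R)$. The target subspace keeps a noticeable weight, and subspaces much farther away are suppressed. The weighted moments of order $t$ can then be compressed to rank $R^{O(t)}N^{O(1)}$. So we can afford only $t=O(L/\log R)$.

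When $R$ is large, this degree is too low to single out the target among $J$ subspaces. It is enough, however, to find a direction whose correlation with the error is of order $R^{-1/10}$. A step in that direction reduces $K$ by a fraction of order $R^{-1/5}$. One sample measures $K$ to relative accuracy $O(R^{-1/2})$, so the gain can be recognized and the list stays short.

Once $K=O(L)$, moments of order $O(L)$ become affordable. The fine stage uses them to contract its error by a constant factor in each round.

The exponent $C$ is very large and we have not optimized it. The theorem is a statement about complexity, and we do not propose the algorithm for practical use.

## V. Definitions Needed for Proving Theorem 4.1

**Definition 5.1 (weighted data).** Fix an $n\times r$ basis matrix $\hat P$ and a number $R\ge1$. Put $\hat\Pi=\hat P\hat P'$, $\Phi=I-\hat\Pi$, and
$$D_j=\|\Phi P_j\|_F^2=\tfrac12\|\Pi_j-\hat\Pi\|_F^2,\qquad q_j=p_j\det(I+P_j'\Phi P_j/R)^{-1/2},$$
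$$\Sigma_j=P_j(I+P_j'\Phi P_j/R)^{-1}P_j',\qquad H_j=I_r-\hat P'\Sigma_j\hat P .$$

Multiplying the law of $x$ by $\exp(-\|\Phi x\|^2/2R)$ gives the measure $\sum_jq_j\mathcal N(0,\Sigma_j)$. Since $\Sigma_j\preceq I$, we have $H_j\succeq0$. This makes the next measure positive.

**Definition 5.2 (dual measure).** For $a\in\mathbb R^n$, define on $\mathbb R^r$
$$\nu_a=\sum_jq_j\,e^{-a'\Sigma_ja/2}\,\mathcal N(\hat P'\Sigma_ja,\;H_j),\qquad M_t(a)=\int u^{\otimes t}\,d\nu_a(u).$$

**Fact 5.3.** The following hold.

1. $p_je^{-D_j/2R}\le q_j\le p_je^{-D_j/4R}$.
2. $0\preceq\Sigma_j\preceq\Pi_j$ and $\operatorname{tr}(\Pi_j-\Sigma_j)\le D_j/R$. Also $\operatorname{tr}H_j\le2D_j$, $\operatorname{tr}(\Phi\Sigma_j\Phi)\le D_j$ and $\|\Sigma_j-\hat\Pi\|_F^2\le5D_j$.
3. $\int\|u\|^{2t}d\nu_a\le t!\,(32R)^t$ for all $t\ge0$.
4. For $\beta\in\mathbb C^r$,
$$\sum_{t\ge0}\frac{\langle M_t(a),\beta^{\otimes t}\rangle}{t!}=e^{\beta'\beta/2}\sum_jq_j\exp\Big(-\tfrac12(a-\hat P\beta)'\Sigma_j(a-\hat P\beta)\Big).\tag{1}$$
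5. For a sample $x$, put $w=\exp(-\|\Phi x\|^2/2R+\mathrm ia'x)$ and $z=\xi-\mathrm i\hat P'x$. Then $\mathbf E[wz^{\otimes t}]=M_t(a)$. For every real tensor $Q$, $\mathbf E|w\langle Q,z^{\otimes t}\rangle|^2\le t!\,(24R)^t\|Q\|_F^2$.

We use (1) to define $M_t(a)$ for complex $a$ as well.

*Proof.* The eigenvalues of $P_j'\Phi P_j$ lie in $[0,1]$ and sum to $D_j$. Together with $y/2\le\log(1+y)\le y$ on $[0,1]$, this gives item 1 and the first sentence of item 2. Next,
$$\operatorname{tr}H_j=D_j+\operatorname{tr}\big(\hat\Pi(\Pi_j-\Sigma_j)\big)\le2D_j,\qquad \|\Sigma_j\Phi\|_F^2\le\operatorname{tr}(\Phi\Sigma_j\Phi)\le D_j .$$
So the four blocks of $\Sigma_j-\hat\Pi$ with respect to $\hat\Pi$ and $\Phi$ have squared Frobenius norms at most $2D_j$, $D_j$, $D_j$ and $D_j$.

For item 3, write a draw from component $j$ as $u=\hat P'\Sigma_ja+y$ with $y\sim\mathcal N(0,H_j)$. Then $\|u\|^2\le2a'\Sigma_ja+2\|y\|^2$, and
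$$\mathbf Ee^{\|y\|^2/16R}=\det(I-H_j/8R)^{-1/2}\le e^{D_j/4R}.$$
By item 1, $\int e^{\|u\|^2/32R}d\nu_a\le1$. This implies item 3.

Item 4 is the moment generating function of $\nu_a$. The right side of (1) also equals $\mathbf E[we^{\beta'z}]$, which gives the mean in item 5. For the second moment, use $|w|^2\le\exp(-\|\Phi x\|^2/2R)$ and $z=-\mathrm i(\hat P'x+\mathrm i\xi)$. Apply Lemma 2.4 to each weighted component, with $m=0$, $S=-H_j$ and $s=1/4R$. The claim follows because $\sum_jq_j\exp(2D_j/16R^2)\le1$. ∎

**Definition 5.4 (coarse update).** Given $X\in\mathcal F$ and $R\ge R_0$, let $\hat P$ hold the top $r$ eigenvectors of $X$. Let $\tau$ be the least odd integer that is at least $200L/\log R$. Put $T_j=\Sigma_j-X$ and
$$G(b)=\sum_jq_j\frac{(b'T_jb/2)^{\tau+1}}{(\tau+1)!},\qquad B(g)=\mathbf E_\xi\,\nabla^2G(g+\mathrm i\xi).$$

**Definition 5.5 (fine update).** Given $\hat P$ and $a$, take $R=1$ and put
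$$\Lambda_a(g)=\int e^{u'g/16-\|u\|^2/512}\,d\nu_a,\qquad \beta_a(g)=\frac1{\Lambda_a(g)}\int u\,e^{u'g/16-\|u\|^2/512}\,d\nu_a .$$

## VI. Proof of Theorem 4.1

### A. Two main lemmas and proof of the theorem

Both lemmas assume Signal Model 3.1 with $N\ge N_0$. Neither needs the subspaces to be distinct.

**Lemma 6.1 (coarse stage).** Algorithm 1 runs in polynomial time and returns at most $N^2$ basis matrices. With probability at least $1-N^{-5}$, for every $j$ one of them has $D_j\le K_*$.

**Lemma 6.2 (fine stage).** Given such a list and $k\ge1$, Algorithm 2 runs in time $N^Ck^2$. With probability at least $1-N^{-5}$, it returns a unit vector $v$ with $\min_j\|P_j'v\|\le2^{-k}$.

*Proof of Theorem 4.1.* Consider one pass of Algorithm 3. Let $\mathcal J_0$ be the set of labels not yet recovered. Almost surely, the discarded samples are exactly those with other labels. Define
$$\mathcal J_h=\{j\in\mathcal J_{h-1}:\|P_j'v_h\|\le\delta\theta_h\}.$$
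Call level $h$ *good* if $\mathcal J_h\neq\emptyset$ and no value $\|P_j'v_h\|$ lies in $(\delta\theta_h,\theta_h/\delta)$.

Suppose that levels $1,\dots,h$ are good, and let $V=[v_1,\dots,v_h]$. A sample with label in $\mathcal J_h$ fails each test with probability at most $\delta^2$, by Chebyshev's inequality. A sample with label in $\mathcal J_0\setminus\mathcal J_h$ passes all the tests with probability at most $\delta$, because some $v_l'x$ has standard deviation at least $\theta_l/\delta$.

For $j\in\mathcal J_h$ we have $\|V'P_j\|_F^2\le n\delta^6$. Write $(I-VV')P_j=Q_jS_j$, where $Q_j$ is a basis matrix and $S_j=(I-P_j'VV'P_j)^{1/2}$. By Pinsker's inequality, $\mathcal N(0,S_j^2)$ is within $n\delta^6$ of $\mathcal N(0,I)$ in total variation.

Compare the algorithm with an ideal run that sees the labels. After level $h$, the ideal run accepts a sample exactly when its label $j$ is in $\mathcal J_h$. It then gives the subroutines a draw from $\mathcal N(0,Q_jQ_j')$. While all levels are good, the two runs can be coupled so that they disagree with probability at most $2n\delta$ per sample drawn.

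In the ideal run, the subroutines see an instance of Signal Model 3.1. By Lemmas 6.1 and 6.2, except with probability $2N^{-5}$, some $j\in\mathcal J_h$ satisfies
$$\|P_j'v_{h+1}\|\le\|Q_j'v_{h+1}\|\le2^{-k}\le\delta\theta_{h+1}.$$
The $N^5$ possible intervals $(\delta\theta_{h+1},\theta_{h+1}/\delta)$ are disjoint. So the chosen one contains one of the $J$ values with probability at most $N^{-4}$. There are at most $N^2$ levels over all passes. Hence all of them are good except with probability $2N^{-2}$.

After a good level $n-r$, every $j\in\mathcal J_{n-r}$ satisfies
$$\|\Pi_j-(I-VV')\|_2=\|V'P_j\|_2<\Delta/2 .$$
Thus $\mathcal J_{n-r}$ has exactly one element, and $r$ samples with that label span its subspace almost surely. The stopping rule ends the run too early with probability at most $Ne^{-N}$.

In the ideal run, an accepted sample costs at most $N$ draws in expectation. By Markov's inequality, the total cost is at most $N^C\log^2(1/\delta)$ except with probability $N^{-2}$. Here $C$ does not depend on $C_1$. Within this budget, the coupling fails with probability at most $2n\delta N^C\log^2(1/\delta)$, which is below $N^{-2}$ for large $C_1$. The failure probabilities sum to less than $1/N$. ∎

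### B. The nested PCA lemma

Both stages get their moments from the next lemma.

**Lemma 6.3.** Fix a constant $c_1\ge1$. Let $\hat P$, $R$, $a\in\mathbb R^n$ and $t$ be given, with $(2R)^t\le N^{c_1}$. In time $N^{O(c_1)}$ we can compute a description of a real tensor $\hat M_t$ such that, with probability at least $1-N^{-c_1}$,
$$\|\hat M_t-M_t(a)\|_F\le N^{-c_1}\sqrt{t!}.$$
From this description, $\langle\hat M_t,b_1\otimes\dots\otimes b_t\rangle$ can be evaluated for any complex vectors $b_l$ in time $N^{O(c_1)}$.

*Proof.* Put $\Theta=(48R)^{2t}\le N^{12c_1}$. Let $\Gamma_l=\int u^{\otimes l}(u^{\otimes l})'d\nu_a$. This is $M_{2l}(a)$ arranged as a matrix. It is positive semidefinite, and its trace is at most $l!(32R)^l$.

Fix a rank $\kappa$ and a batch size $\alpha$. We build subspaces $\mathcal V_0=\mathbb R$ and $\mathcal V_l\subseteq\mathcal V_{l-1}\otimes\mathbb R^r$. At level $l$, estimate the compression of $\Gamma_l$ to $\mathcal V_{l-1}\otimes\mathbb R^r$ from $\alpha$ fresh samples, using the real part of the estimator in Fact 5.3(5). Let $\mathcal V_l$ be the span of the top $\kappa$ eigenvectors of this estimate, or the whole space if its dimension is smaller.

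Store a basis of each $\mathcal V_l$ in the coordinates of $\mathcal V_{l-1}\otimes\mathbb R^r$. The projection of a product tensor onto $\mathcal V_l$ then takes $l$ matrix-vector products of size at most $\kappa\times\kappa r$.

By Fact 5.3(5) and $(2l)!\le4^l(l!)^2$, the estimate at level $l$ has expected squared Frobenius error at most $(\kappa r)^2(l!)^2\Theta/\alpha$. Choose $\alpha$ polynomial in $\kappa$ and $N^{c_1}$, so that every error is at most $l!/\kappa$ except with probability $N^{-c_1}/2$.

Let $\Psi_l$ be the projector onto $\mathcal V_l$. Let $\Xi_l=\Psi_{l-1}\otimes I-\Psi_l$ be the projector onto the part dropped at level $l$. By Weyl's inequality,
$$\|\Xi_l\Gamma_l\Xi_l\|_2\le\frac{\operatorname{tr}\Gamma_l}{\kappa}+\frac{2\,l!}{\kappa}\le\frac{3\,l!\,(32R)^l}{\kappa}.$$

Define $A_lf=\int f(u)u^{\otimes l}d\nu_a$ for $f\in L^2(\nu_a)$. Then $\Gamma_l=A_lA_l^*$, and $M_t(a)$ arranged as a matrix is $A_lA_{t-l}^*$. Hence
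$$\|(\Xi_l\otimes I)M_t(a)\|_F^2\le\|\Xi_l\Gamma_l\Xi_l\|_2\,\operatorname{tr}\Gamma_{t-l}\le3\,t!\,\Theta/\kappa .$$
The projectors $\Xi_l\otimes I$, for $1\le l\le t$, are mutually orthogonal and sum to $I-\Psi_t$. Therefore $\|(I-\Psi_t)M_t(a)\|_F^2\le3t\cdot t!\,\Theta/\kappa$.

Finally, let $\hat M_t$ be the estimate of $\Psi_tM_t(a)$ from $\alpha$ further samples. Its expected squared error is at most $\kappa\,t!\,\Theta/\alpha$. Choosing first $\kappa$ and then $\alpha$ of size $N^{O(c_1)}$ finishes the proof. ∎

### C. Proof of Lemma 6.1

The constants in this subsection do not depend on $R_0$. We choose $R_0$ large in terms of them, and then choose $N_0$.

The proof uses two lemmas with a common setting. Let $K=RL\le r$ with $R\ge R_0$. Let $X\in\mathcal F$ and $Y=\Pi_1-X$, with $\|Y\|_F^2\le K$. Let $g\sim\mathcal N(0,I+Y/2)$. This is the law of $g$ in Algorithm 1 when $x_0$ has label 1.

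The nearest rank-$r$ projector to $X$ is $\hat\Pi$, so $\|\hat\Pi-X\|_F^2\le K$. Put $K_j=K+D_j$. By Fact 5.3,
$$D_1\le2K,\qquad q_1\ge N^{-2},\qquad \|T_j\|_2\le1,\qquad \|T_j\|_F^2\le6K_j .\tag{2}$$
Also $R^\tau\le N^{202}$, and $\tau/L$ is below any desired constant once $R_0$ and $N_0$ are large.

**Lemma 6.4 (the update can be computed).** Given $X$, $R$ and $g$, we can compute in polynomial time a real symmetric $\hat B$ with $\|\hat B-B(g)\|_F\le N^{-5}$. This holds with probability at least $0.9$, including the randomness of $g$.

The proof is in Appendix B.

**Lemma 6.5 (the update reduces the error).** Suppose also that $\|Y\|_F^2\ge K/2$. With probability at least $0.9$ over $g$, the following holds. For every symmetric $\hat B$ with $\|\hat B-B(g)\|_F\le N^{-5}$, there is an integer $|i|\le CL$ such that
$$\|\Pi_1-\operatorname{clip}(X+2^i\hat B)\|_F^2\le K(1-R^{-1/4}).$$

*Proof.* Put $Z_j=g'T_jg-\operatorname{tr}T_j$. By Theorem 2.1 and a union bound, with probability at least $0.9$ we have, for all $j$,
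$$\big|Z_j-\tfrac12\langle T_j,Y\rangle\big|\le C\sqrt{K_jL},\qquad \|T_jg\|^2\le CK_j .\tag{3}$$
Fix such a $g$. Then $|Z_j|\le CK_j$. Moreover,
$$\langle T_1,Y\rangle\ge\|Y\|_F^2-\operatorname{tr}(\Pi_1-\Sigma_1)\ge K/2-2L,$$
so $Z_1\ge K/5$.

*Step 1: a formula for $B(g)$.* For complex $|s|\le1/2$ and $b=g+\mathrm i\xi$, a Gaussian integral gives
$$\ell_j(s):=\mathbf E_\xi e^{sb'T_jb/2}=\det(I+sT_j)^{-1/2}\exp\Big(\tfrac s2\,g'T_j(I+sT_j)^{-1}g\Big).$$
Thus $\ell_j(s)=\exp(sZ_j/2+\phi_j(s))$, where
$$\phi_j(s)=-\tfrac12\operatorname{tr}\big(\log(I+sT_j)-sT_j\big)-\tfrac{s^2}2\,g'T_j^2(I+sT_j)^{-1}g .$$
Differentiating twice in $g$ gives $\nabla_g^2\ell_j(s)=s\,\ell_j(s)\,(T_j+E_j(s))$, where
$$E_j(s)=-sT_j^2(I+sT_j)^{-1}+s(I+sT_j)^{-1}T_jgg'T_j(I+sT_j)^{-1}.$$
By (2) and (3),
$$|\phi_j(s)|\le CK_j|s|^2,\qquad \|E_j(s)\|_*\le CK_j|s| .\tag{4}$$
Taking the coefficient of $s^{\tau+1}$ yields
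$$B(g)=\sum_jq_j(W_jT_j+F_j),\qquad W_j=[s^\tau]\ell_j,\quad F_j=[s^\tau](\ell_jE_j).$$

Let $\eta=R^{-1/10}$. Call $j$ *far* if $D_j>100K$. Otherwise call it *strong* if $|Z_j|\ge\eta K$, and *weak* if not. Label 1 is strong.

*Step 2: strong labels.* Substitute $s=2\tau\sigma/Z_j$. For $|\sigma|\le3$ we have $|s|\le1/2$, and
$$|\phi_j(s)|\le\frac{C\tau^2}{\eta^2K}\le\frac{C\tau}{\eta^2R}\le\delta_0\tau .$$
So Lemma 2.5 applies. Since $\tau$ is odd, $W_j$ has the sign of $Z_j$, and $|W_j|\ge c(|Z_j|/2\tau)^\tau$. Cauchy's formula on the circle provided by that lemma, together with (4), gives
$$\|F_j\|_*\le C|W_j|\,\tau/\eta .$$
Put $W=\sum_{j\text{ strong}}q_j|W_j|$. Label 1 alone gives
$$W\ge cN^{-2}(K/10\tau)^\tau\ge cN^{-2}.\tag{5}$$

*Step 3: weak and far labels.* For $|s|\le1/2$ we have $\|T_j+E_j(s)\|_*\le CN$, because $K_j\le2N$.

For a weak label, use the circle $|s|=\tau/\eta K$. On it, $|\ell_j|\le e^\tau$ by (4). By Cauchy's formula and (5), the weak labels contribute to $B(g)$ a total nuclear norm of at most
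$$CN(e\eta K/\tau)^\tau\le CN^3(10e\eta)^\tau W\le CN^3R^{-\tau/20}W\le CN^{-7}W .$$

Next use the circle $|s|=c_0/R$. The constant $c_0$ is chosen so that $|\ell_j|\le e^{K_j/8R}$ on this circle for every $j$. Then
$$q_j|\ell_j|\le p_jN^{1/8}e^{-D_j/8R}.$$
We may assume $\tau\le c_0L/10$, that is, $R/c_0\le K/10\tau$. The far labels therefore contribute a nuclear norm of at most $CN^{-11}(R/c_0)^\tau\le CN^{-9}W$. The same circle shows that $W\le N^{1/8}(R/c_0)^\tau$, which is polynomial.

*Step 4: the new error.* Let $B_0=W^{-1}\sum_{j\text{ strong}}q_jW_jT_j$. For each strong label, (3) gives $\operatorname{sign}(W_j)\langle T_j,Y\rangle\ge\eta K$. Steps 2 and 3 now show that $\hat B=W(B_0+F)$, with
$$\langle B_0,Y\rangle\ge\eta K,\qquad \|B_0\|_F^2\le606K,\qquad \|F\|_*\le CL/\eta .$$

Choose $i$ so that $\gamma=2^iW$ lies in $[\eta/2000,\eta/1000]$. The bounds on $W$ give $|i|\le CL$. Put $Y^+=\Pi_1-\operatorname{clip}(X+2^i\hat B)$. Since $\Pi_1\in\mathcal F$, the optimality condition for the projection gives
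$$\|Y^+\|_F^2\le\langle Y-\gamma B_0-\gamma F,\;Y^+\rangle .$$
Also $\|Y^+\|_2\le1$. Hence
$$\|Y^+\|_F^2\le\|Y-\gamma B_0\|_F^2+2\gamma\|F\|_*\le K-2\gamma\eta K+606\gamma^2K+\frac{C\gamma K}{R\eta}\le K(1-\gamma\eta).$$
Finally, $\gamma\eta\ge R^{-1/5}/2000\ge R^{-1/4}$. ∎

*Proof of Lemma 6.1.* We show that, at the start of each round, every $j$ has some $X\in\mathcal L$ with $\|\Pi_j-X\|_F^2\le K$. This holds initially. Condition on it at the start of a round, and fix $j$ and such an $X$.

Call a candidate good for $j$ if its squared error is at most $K(1-R^{-1/4})$. If $X$ has squared error below $K/2$, then $X$ itself is good. Otherwise, by Lemmas 6.4 and 6.5, each of the $N^2$ independent trials yields a good candidate with probability at least $1/2N$. So a good candidate exists except with probability $e^{-N/2}$.

There are at most $N^5$ candidates. Consider one of them, $X$, with squared error $\varepsilon=\|\Pi_j-X\|_F^2$, and a pruning sample with label $j$. The pruning statistic has mean $\varepsilon$. The matrix $P_j'(I-X)P_j$ has Frobenius norm at most $\sqrt\varepsilon$ and spectral norm at most 1. By Theorem 2.1, except with probability $N^{-7}$, the statistic is within $C(\sqrt{L\varepsilon}+L)$ of $\varepsilon$ for every pair of a candidate and a sample.

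A sample with label $j$ therefore selects a candidate whose squared error is at most
$$K(1-R^{-1/4})+C\sqrt{KL}\le K(1-R^{-1/4}/2).$$
Every label occurs among the pruning samples except with probability $Ne^{-N}$. This proves the claim for the next round.

Each round lowers $K$ by at least 1, so there are at most $N$ rounds. A union bound gives the stated probability. At the end $K\le R_0L$, and, as in (2), $D_j\le2K\le K_*$. ∎

### D. Proof of Lemma 6.2

From here on, constants may depend on $R_0$. Thus $K_*=O(L)$ and $\omega^2=O(L)$.

**Lemma 6.6.** Let $\hat P$ and $a$ be given. Suppose that an unknown $\beta_*\in\mathbb R^r$ satisfies $\|\beta_*\|\le\omega$ and, for some $j$,
$$D_j\le K_*,\qquad \|P_j'(a-\hat P\beta_*)\|^2\le2K_* .$$
Let $g\sim\mathcal N(0,I_r)$. In polynomial time we can compute an estimate of $\beta_a(g)$ which, with noticeable probability, is within $9\sqrt{K_*}$ of $\beta_*$.

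*Proof.* Put
$$\sigma_l^2=(a-\hat P\beta_*)'\Sigma_l(a-\hat P\beta_*),\qquad F=\sum_lq_le^{-\sigma_l^2/2}.$$
The term $l=j$ gives $F\ge e^{-2K_*}$.

Let $\nu_*$ be the probability measure proportional to $e^{u'\beta_*}\nu_a$. By (1), its normalizing constant is $e^{\|\beta_*\|^2/2}F\ge F$. It is a Gaussian mixture with weights $\pi_l=q_le^{-\sigma_l^2/2}/F$, means $\beta_*+\hat P'\Sigma_l(a-\hat P\beta_*)$ and covariances $H_l$. By Jensen's inequality and Fact 5.3(1),
$$\sum_l\pi_l\big(D_l/4+\sigma_l^2/2\big)\le\log(1/F)\le2K_* .$$
Therefore
$$\mathbf E_{\nu_*}\|u-\beta_*\|^2\le\sum_l\pi_l(\sigma_l^2+2D_l)\le16K_* .\tag{6}$$

For the analysis, draw $u\sim\nu_*$ and put $\tilde g=16\beta_*+u/16+\xi$. Expanding the Gaussian density shows that the joint law of $(u,\tilde g)$ is
$$\frac{e^{u'\tilde g/16-\|u\|^2/512}}{e^{\|\beta_*\|^2/2}F}\;\nu_a(du)\;\mathcal N(16\beta_*,I)(d\tilde g).$$
This has two consequences.

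- We have $\mathbf E[u\mid\tilde g]=\beta_a(\tilde g)$. By (6) and the inequalities of Jensen and Markov, $\|\beta_a(\tilde g)-\beta_*\|\le8\sqrt{K_*}$ with probability at least $3/4$.
- The density of $\tilde g$ with respect to $\mathcal N(16\beta_*,I)$ is at most $\Lambda_a/F$. So $\Lambda_a(\tilde g)\ge F/4$ with probability at least $3/4$.

Both events hold with probability at least $1/2$. Since $\mathbf E\|16\beta_*+u/16\|^2=O(L)$, Lemma 2.3 shows that both hold for a standard Gaussian $g$ with noticeable probability.

It remains to compute $\beta_a(g)$. With $b=g+\mathrm i\xi$,
$$\Lambda_a(g)=\sum_{t\ge0}\frac{\mathbf E_\xi\langle M_t(a),b^{\otimes t}\rangle}{16^t\,t!}.$$
The numerator of $\beta_a(g)$ is the same series with $M_{t+1}(a)$ in place of $M_t(a)$ and one index left free. By Fact 5.3(3), $\|M_t(a)\|_F^2\le t!\,32^t$. By the last sentence of Lemma 2.4, the $t$-th term of either series has $L^2$ norm over $(g,\xi)$ at most $2^{-t}\sqrt{32(t+1)}$.

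Fix any constant $c_2$. Truncate both series at $t=O(L)$, replace the tensors by those of Lemma 6.3, and average the real parts over polynomially many $\xi$. By Lemma 2.4 and Chebyshev's inequality, both series are obtained to within $N^{-c_2}$ except with probability $N^{-c_2}$.

On the noticeable event above, $\Lambda_a(g)\ge N^{-C}$ and $\|\beta_a(g)\|\le2\omega$. For large $c_2$, the computed ratio is then within $\sqrt{K_*}$ of $\beta_a(g)$, and the success probability remains noticeable. ∎

*Proof of Lemma 6.2.* Write $\mu(v)=\min_j\|P_j'v\|$. The test statistic of a candidate $v^+$ has mean
$$\sum_jp_j\exp\big(-12L\|P_j'v^+\|^2/\rho^2\big).$$
This is at least $N^{-1.12}$ if $\mu(v^+)\le\rho/10$. It is at most $N^{-3}$ if $\mu(v^+)>\rho/2$. By Hoeffding's inequality, all test averages in all rounds are within $N^{-3}$ of their means, except with probability $N^{-6}$. Then candidates of the first kind pass, and those of the second kind fail.

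*Round 0.* With probability at least $N^{-2}$, the chosen $\hat P$ has $D_1\le K_*$. The span of $\hat P$ and $e$ has dimension $r+1$. So it contains a unit vector $y=\hat Py_1+\vartheta_*e$ with $P_1'y=0$. With constant probability, $|\vartheta-\vartheta_*|\le10^{-3}$.

In that case Lemma 6.6 applies with $\beta_*=-\omega y_1$, because
$$a-\hat P\beta_*=\omega y+\omega(\vartheta-\vartheta_*)e .$$
So, with noticeable probability, the candidate is within $1/100$ of $y$. Such a candidate is not discarded and passes the test.

*Later rounds.* Suppose that $\|P_j'v\|\le\rho$, and put $y=\Pi_jv/\rho$. With probability at least $N^{-3}$, we have $D_j\le K_*$ and $x_0=P_j\zeta$ has label $j$. By Markov's inequality, $\|\Phi P_j\zeta\|^2\le2K_*$ with probability at least $1/2$. Apply Lemma 2.3 with the shift $\omega P_j'y$, whose squared norm is $O(L)$. It shows that, with noticeable probability,
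$$\|\Phi(x_0-\omega y)\|^2\le2K_* .$$
In that case put $\beta_*=\omega\hat P'y$. Then
$$a-\hat P\beta_*=\frac\omega\rho(I-\Pi_j)v+\Phi(\omega y-x_0),$$
so Lemma 6.6 applies. With noticeable probability, the candidate is within $11\rho/1000$ of $(I-\Pi_j)v$. Such a candidate is not discarded and passes the test.

With $N^Ck$ candidates per round, every round produces such a candidate, except with total probability $N^{-6}$. By induction, the vector selected in round $i$ has $\mu(v)\le2^{-i}/10$, which is the value of $\rho$ in the next round.

The moves after round 0 have total length at most $\sum_{i\ge1}2\cdot2^{-i}/5=0.4$. So the final vector has norm at least $1/2$, and its normalization has $\mu\le2^{-k}$. Each round needs one batch of test samples for its $N^Ck$ candidates. Since Hoeffding's inequality needs only a logarithm of the number of tests, the first $N^C\lceil\log(2k)\rceil$ candidates and the same number of test samples already give all the probability bounds above. Using only these, the total cost is at most $N^Ck^2$. ∎

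## VII. Conclusions and Future Work

A union of equidimensional subspaces in arbitrary position can be recovered exactly from isotropic samples in polynomial time. The projected residual plays two roles in the algorithm. It suppresses distant subspaces, which makes the moments compressible, and it measures the error well enough to recognize progress.

Three cases are not covered. The first is unequal dimensions, which matter because the bound $\operatorname{tr}H_j\le2D_j$ fails for a subspace of lower dimension than the estimate. The second is non-isotropic components, for which the dual measure need not be positive. The third is noisy data. It would also be useful to have an algorithm with a small exponent.

## Appendix A: Proofs of Preliminary Lemmas

*Proof of Lemma 2.3.* By convexity, the relative entropy of the law of $\xi+w$ with respect to that of $\xi$ is at most $\mathbf E\|w\|^2/2$. By data processing, it is at least $\frac12\log(1/\mathbf P(\xi\in E))-\log2$. ∎

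*Proof of Lemma 2.4.* Let $f(b)=\langle Q,b^{\otimes t}\rangle$. Let $z$ have independent standard Gaussian real and imaginary parts. Distinct monomials in $z$ are orthogonal, and $\mathbf E|z_1|^{2l}=2^ll!$. Hence $\mathbf E|f(z)|^2=2^tt!\,\|\operatorname{Sym}Q\|_F^2$, which gives the last claim. Theorem 2.2, applied to the real and imaginary parts of $f$, gives
$$(\mathbf E|f(z)|^4)^{1/2}\le6^t\,t!\,\|Q\|_F^2 .$$

Every nonconstant monomial in $z$ has mean zero. So, by homogeneity and Jensen's inequality,
$$s^t|f(b)|^2\le\mathbf E_z\big|f(\sqrt s\,b+\sqrt{1-s}\,z)\big|^2 .$$
For $b=g+\mathrm i\xi$, the argument on the right has real part $\mathcal N(\sqrt s\,m,I+sS)$ and an independent standard imaginary part. Its density with respect to the law of $z$ has squared $L^2$ norm
$$\det(I-s^2S^2)^{-1/2}\exp\big(s\,m'(I-sS)^{-1}m\big)\le\exp\big(s^2\|S\|_F^2+2s\|m\|^2\big).$$
The Cauchy–Schwarz inequality completes the proof. ∎

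*Proof of Lemma 2.5.* Cauchy's estimates give $|\phi'|,|\phi''|\le2\delta_0\tau$ on $|\sigma|\le2$, where primes here denote derivatives. By the intermediate value theorem, there is a real $\varrho$ with $\tau\varrho+\varrho\phi'(\varrho)=\tau$ and $|\varrho-1|\le4\delta_0$. Put
$$h(\theta)=\tau\varrho(e^{\mathrm i\theta}-1)+\phi(\varrho e^{\mathrm i\theta})-\phi(\varrho)-\mathrm i\tau\theta,\qquad h_0(\theta)=\tau(e^{\mathrm i\theta}-1-\mathrm i\theta).$$
Both functions vanish at $0$ together with their first derivatives. Their second derivatives differ by at most $16\delta_0\tau$. Hence $|h-h_0|\le8\delta_0\tau\theta^2$.

On $[-\pi,\pi]$ we have $\operatorname{Re}h_0\le-\tau\theta^2/5$. So for $\delta_0\le1/80$,
$$\int|e^h|\le C/\sqrt\tau,\qquad \int|e^h-e^{h_0}|\le C\delta_0/\sqrt\tau .$$
On the other hand, $\frac1{2\pi}\int e^{h_0}=e^{-\tau}\tau^\tau/\tau!\ge1/(e\sqrt\tau)$. For small $\delta_0$, the real number $[\sigma^\tau]F$ therefore satisfies
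$$[\sigma^\tau]F=F(\varrho)\varrho^{-\tau}\,\frac1{2\pi}\int e^h\ge c\,F(\varrho)\varrho^{-\tau}/\sqrt\tau .$$
Together with the bound on $\int|e^h|$, this proves the second claim. The first follows from $F(\varrho)\varrho^{-\tau}\ge e^{(1-\delta_0)\tau}\ge\sqrt\tau$. ∎

*Proof of Lemma 2.6.* Let $f_d$ be the Taylor polynomial of $f$ of degree at most $d$ in each variable. On the unit bidisc, $|f-f_d|\le60^{-d}A$.

On the unit disc, the moduli of the Lagrange polynomials for the $d+1$ nodes sum to at most
$$\sum_{l=0}^d\frac{d^d}{l!\,(d-l)!}\le(2e)^d .$$
So the interpolant differs from $f_d$ by at most $(2e)^{2d}(\epsilon+60^{-d}A)$ on the unit bidisc. By Cauchy's formula, each of its coefficients does too. Finally, $(2e)^2<30$. ∎

## Appendix B: Proof of Lemma 6.4

We first reduce the task to evaluating $G$ at random points. We then obtain those values from Lemma 6.3.

*Step 1: reduction to values of $G$.* Put $b=g+\mathrm i\xi$. Gaussian integration by parts gives
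$$B(g)=\mathbf E_\xi\big[G(b)(I-\xi\xi')\big].$$
The mean of $b'T_jb$ over $(g,\xi)$ is $\langle T_j,Y\rangle/2$. By Theorem 2.1 and $\tau\le L$, its $L^{4(\tau+1)}$ norm is at most $CK_j$. By Fact 5.3(1),
$$(\mathbf E|G(b)|^4)^{1/4}\le\sum_jq_j\frac{(CK_j)^{\tau+1}}{(\tau+1)!}\le(CR)^{\tau+1}\sum_jq_je^{K_j/4R}\le(CR)^{\tau+1}N^{1/4}.$$
This is polynomial. So, with probability at least $0.99$, an average over polynomially many draws of $\xi$ is within $N^{-5}/2$ of $B(g)$, and every draw has $\|I-\xi\xi'\|_F\le N^2$.

Fix this number of draws. It suffices to evaluate each $G(b)$ to within $N^{-8}$ and to take the real part of the average.

*Step 2: bounds on quadratic forms.* For one draw, put $\beta=\hat P'b$, $a_1=\Phi g$ and $a_2=\Phi\xi$. Then $b=\hat P\beta+a_1+\mathrm ia_2$.

By Fact 5.3(2), the diagonal blocks of $\Sigma_j-\hat\Pi$ have traces $O(D_j)$, and the whole matrix has squared Frobenius norm $O(D_j)$. By Theorem 2.1 and a union bound, the following holds with probability at least $0.99$. For all draws, all $j$, and all $y_1,y_2\in\{\hat P\beta,a_1,a_2\}$,
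$$|y_1'(\Sigma_j-\hat\Pi)y_2|\le CK_j,\qquad |b'(X-\hat\Pi)b|\le CK .\tag{7}$$

*Step 3: $G(b)$ in terms of Taylor coefficients.* Let $\epsilon=c/\sqrt R$. For $t\ge0$ define the entire function
$$f_t(\alpha_1,\alpha_2)=\frac1{t!}\big\langle M_t(\epsilon\alpha_1a_1+\epsilon\alpha_2a_2),\;\beta^{\otimes t}\big\rangle .$$
Since $a_1,a_2\perp\hat P$, identity (1) becomes
$$\sum_ts^tf_t(\alpha_1,\alpha_2)=\sum_jq_j\,e^{-y'(\Sigma_j-\hat\Pi)y/2},\qquad y=s\hat P\beta-\epsilon\alpha_1a_1-\epsilon\alpha_2a_2 .\tag{8}$$

Let $|s|=\epsilon$ and $|\alpha_1|,|\alpha_2|\le60$. If $c$ is small, then (7) bounds the right side of (8) by $\sum_jq_je^{K_j/4R}\le N^{1/4}$. So $|f_t|\le\epsilon^{-t}N^{1/4}$ on this bidisc. The bound is polynomial for $t\le2\tau+2$.

Now set $(\alpha_1,\alpha_2)=(-s/\epsilon,-\mathrm is/\epsilon)$ in (8), so that $y=sb$. Since $\tau+1$ is even,
$$G(b)=[s^{2\tau+2}]\Big(e^{s^2b'(X-\hat\Pi)b/2}\sum_ts^tf_t(-s/\epsilon,-\mathrm is/\epsilon)\Big).$$
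Thus $G(b)$ is a known linear combination of the Taylor coefficients of $f_0,\dots,f_{2\tau+2}$ of total degree at most $2\tau+2$. The multipliers are polynomially bounded. This follows from (7) and from $(CK)^l/l!\le R^lN^C$ for $l\le\tau+1$.

Apply Lemma 2.6 with $d=O(L)$. It remains to evaluate each of these $f_t$ at $O(L^2)$ real points, to a fixed inverse polynomial accuracy.

*Step 4: evaluation at real points.* At a real point, $a=\epsilon\alpha_1a_1+\epsilon\alpha_2a_2$ is real. Lemma 6.3 then gives a tensor $\hat M_t$, and we use the estimate $\langle\hat M_t,\beta^{\otimes t}\rangle/t!$.

The error tensor $Q=\hat M_t-M_t(a)$ depends only on $\Phi g$, $\Phi\xi$ and fresh randomness. Condition on these. Then $\hat P'\xi$ is standard Gaussian and independent of $\hat P'g$, and $\hat P'g\sim\mathcal N(m,I+S)$.

Write $Y$ in blocks with respect to $\hat\Pi$ and $\Phi$. The formula for Gaussian conditioning gives
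$$\operatorname{Cov}(m)=\tfrac14Y_{12}(I+Y_{22}/2)^{-1}Y_{21},\qquad S=\tfrac12Y_{11}-\operatorname{Cov}(m).$$
Since $\|Y\|_2\le1$ and $\|Y\|_F^2\le K$, we have $\|S\|_2\le1$, $\|S\|_F^2\le K$ and $\mathbf E\|m\|^2\le K/2$. The vector $m$ depends only on $\Phi g$. So the event $\|m\|^2\le50K$ is common to all draws, and it has probability at least $0.99$.

On this event, suppose that Lemma 6.3 succeeds. Lemma 2.4 with $s=1/2R$ then bounds the conditional mean square error of our estimate by
$$\frac{\|Q\|_F^2}{t!}\,(12R)^tN^C\le N^{C-2c_1}.$$
Here $C$ does not depend on $c_1$, and neither does the number of evaluations. For a large constant $c_1$, Markov's inequality and a union bound show that all evaluations have the required accuracy except with probability $0.01$. The failure probabilities of the four steps sum to less than $0.1$. ∎
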